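\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
\Large{\textbf{On the spectral measures of the random\\ Calogero--Moser Lax operator}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Anderson model on $\bZ$ with the critically decaying hopping $\ri g/(k-l)$. For \emph{any} coupling $g>0$ and any single-site density of finite Fisher information, we prove that almost surely there are no eigenvalues, and that the spectral measure has the \emph{exact local dimension} $1-(1-2\pi g\rho(x))^2$, where $\rho$ is the density of states. At strong disorder the spectrum is therefore purely singular continuous.
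\end{abstract}

\section{Introduction}

How slowly the hopping may decay before localization is lost is one of the oldest questions about random operators. For hopping of size $|k-l|^{-r}$ in $d$ dimensions, the spectrum is pure point at strong disorder whenever $r>d$ (see \cite{AM}, and \cite{JS} for recent refinements). At $r=d$, the resonance arguments of Anderson \cite{And} and Levitov \cite{Lev} predict that no amount of disorder localizes the states, which should be fractal instead \cite{EM}. This prediction is delicate, since one-dimensional hopping of constant sign is expected to violate it \cite{DKSS}. There are rigorous results for power-law matrices with independent random hopping (see e.g.\ \cite{FYY}), and exact dimensions are known for decaying, hence non-ergodic, random potentials \cite{KLS}. However, for translation invariant hopping with $r=d$ and an i.i.d.\ potential, we know of no proof that eigenvalues are absent, and of no exact value of a fractal dimension.

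Here we answer both questions for the operator
\begin{equation}
H=T+V \ \text{ on } \ell^2(\bZ),\qquad
T_{kl}=\frac{\ri g\,(1-\delta_{kl})}{k-l},\qquad V_{kl}=v_k\delta_{kl},
\label{H}
\end{equation}
where $g>0$ and the $v_k$ are independent with a common density $h$. We assume only that $h$ has finite Fisher information, that is, $\sqrt h\in H^1(\mathbb R)$. This covers Gaussian and Cauchy disorder of any strength. The operator (\ref{H}) is the Lax matrix of the rational Calogero--Moser system with positions $k$ and momenta $v_k$. Its finite sections were proposed as a critical ensemble by Bogomolny, Giraud and Schmit \cite{BGS}. The closest earlier work is \cite{BG1}, where their fractal dimensions are studied numerically and in perturbation theory. We determine the dimension of the spectral measure at almost every energy and for every coupling; the result is Theorem 6.

The method comes from the scattering theory of Sutherland models, as developed by Ruijsenaars \cite{Rui} and by Pusztai \cite{Pus}. There a commutation relation, of rank one up to an explicit term, reduces an asymptotic problem to quotients of determinants of Cauchy-type matrices. We use the relation three times. It expresses an eigenvector component as such a quotient, it locates the zeros of the numerator, and it yields a closed formula for the derivative of the quotient under a deformation of the positions. We combine it with Lloyd's averaging over Cauchy variables \cite{Llo}, applied to slowly varying shifts of the potential in the spirit of Mermin and Wagner \cite{MW}.

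Section 2 recalls the averaging tools and bounds the density of states. Section 3 contains the proof of the dimension formula. Its scope is discussed in Section 4, and two auxiliary estimates are placed in the Appendix.

\section{Preliminaries}

Throughout, sequences are identified with diagonal matrices, $\im A=(A-A^*)/2\ri$, and $\|\cdot\|_2$ is the norm of $L^2(\bP)$. The restriction of $H$ to a set $B$ of sites is $H_B$. The integer $N$ is always large, and the constants $C$ do not depend on it.

\subsection{Averaging over the potential}

Let $\mu$ be the spectral measure of $H$ at the site $0$, and put $b_k=\ri g/k$ for $k\neq0$. For $\im\zeta>0$ the Schur complement formula gives
\begin{equation}
\int\frac{\mu(\rd x)}{x-\zeta}=\frac1{v_0-w(\zeta)},\qquad
w(\zeta)=\zeta+b^*(H_{\bZ\setminus\{0\}}-\zeta)^{-1}b .
\label{w}
\end{equation}
The function $w$ does not involve $v_0$ and maps the upper half-plane into itself. Hence $|w'(\zeta)|\le\im w(\zeta)/\im\zeta$, and finite limits $w(x+\ri0)$ exist for almost all $x$.

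The density $h$ is bounded and continuous. Let $\tilde h(z)=\pi^{-1}\int h(v)\im(v-z)^{-1}\rd v$ be its harmonic extension to the closed upper half-plane. Integrating (\ref{w}) over $v_0$ gives the spectral averaging formula \cite{SW}
\begin{equation}
\int \mu(\rd x)\,h(v_0)\,\rd v_0=\tilde h(w(x+\ri0))\,\rd x .
\label{aver}
\end{equation}
In particular $\bE\mu$ has a density $\rho\le\|h\|_\infty$, the density of states. We write $m(\zeta)=\int(x-\zeta)^{-1}\rho(x)\,\rd x$ and
\begin{equation}
f(x)=2\pi g\rho(x),\qquad D(x)=2f(x)-f(x)^2 .
\label{D}
\end{equation}

Three elementary facts will be needed. First, let $A$ be the sum of a fixed matrix and a diagonal matrix with entries $\pm v_k$. Suppose that $\im A\ge\phi$ for a diagonal matrix $\phi\ge1/N$. Evaluating $\im A$ on a column of $A^{-1}$ we find
\begin{equation}
\sum_l\phi_l|(A^{-1})_{lk}|^2\le|\im(A^{-1})_{kk}|,
\label{ward}
\end{equation}
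and the same holds for rows. Thus $(A^{-1})_{kk}=(\pm v_k+z)^{-1}$ with $z$ independent of $v_k$ and $\im z\ge1/N$. The average over $v_k$ alone therefore satisfies
\begin{equation}
\bE_k|\im(A^{-1})_{kk}|\le\pi\|h\|_\infty,\qquad \bE_k|(A^{-1})_{kk}|\le C\log N .
\label{one}
\end{equation}

Second, for a standard Cauchy variable $s$ we have Poisson's formula $\bE\,\Phi(s)=\Phi(\ri)$. It holds if $\Phi$ is bounded and analytic in the closed upper half-plane. It also holds if $\Phi=\log|p|$ for a polynomial $p$ without zeros there. For the lower half-plane, $\ri$ is replaced by $-\ri$.

Third, for a fixed real sequence $\xi$ the laws of $v+\xi$ and $v$ satisfy
\begin{equation}
\mathrm{dist}_{\mathrm{TV}}(v+\xi,v)\le C\|\xi\|_{\ell^2}.
\label{TV}
\end{equation}
Indeed, the squared Hellinger distance is subadditive over the sites, and the site $k$ contributes at most $\xi_k^2\int|(\sqrt h)'|^2$.

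\subsection{The density of states}

The Toeplitz operator $T$ has the symbol $g(\pi-\vartheta)$, $0<\vartheta<2\pi$. Conjugation by the diagonal matrix $e^{\ri\alpha k}$, $0<\alpha<2\pi$, translates this symbol and fixes $V$. So for an interval $B$ of $N$ sites, $H_B$ is unitarily equivalent to $H_B-g\alpha+2\pi g\Pi$. Here $0\le\Pi\le1$ is the Toeplitz matrix of the indicator function of an arc of length $\alpha$.

By Szeg\H o's theorem \cite{GS}, for $0<\eps<1$ the matrix $\Pi$ has $N\alpha/2\pi+o(N)$ eigenvalues above $\eps$. By the min-max principle, this number bounds the number of eigenvalues of $H_B$ in any half-open interval of length $g\alpha-2\pi g\eps$. Theorem A2 shows that the normalized mean counting measure of $H_B$ tends to $\rho(x)\rd x$. Letting $N\to\infty$ and then $\eps\to0$, we see that an interval of length $g\alpha$ has $\rho$-mass at most $\alpha/2\pi$. This proves the following bound.

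\head{Lemma 1} \emph{For almost all $x$ we have $0\le f(x)\le1$.}

\section{Local dimensions}

Until Subsection 3.5 we fix $\delta>0$ and an energy $x$ at which $m(x+\ri\eta)$ has a finite limit, as $\eta\downarrow0$, with imaginary part $\pi\rho(x)$. Almost every $x$ qualifies. Constants may depend on $g$, $h$, $x$ and $\delta$. We work on
\[
\Lambda=\{-n_-,\dots,n_+\},\qquad \Lambda'=\Lambda\setminus\{0\},\qquad \delta N\le n_\pm\le N .
\]

\subsection{The commutation relation}

For $0\le\tau\le1$ and $k\in\Lambda'$ put
\[
\sigma_k=\mathrm{sgn}\,k,\qquad \lambda_k=(1+\tau|k|)^{-1},\qquad q_k=k\lambda_k,\qquad K_k=g\lambda_k/k .
\]
Write $Q=\mathrm{diag}(q_k)$ and define a Hermitian matrix on $\Lambda'$ by
\[
L_{kk}=v_k-x,\qquad L_{kl}=\frac{\ri g\lambda_k\lambda_l}{q_k-q_l}\quad(k\ne l).
\]
If $k\neq l$ have the same sign, then $L_{kl}=T_{kl}$. If $k>0>l$, then $L_{kl}=\ri g/(k-l+2\tau|kl|)$. So $L=H_{\Lambda'}-x$ for $\tau=0$, while $\tau>0$ weakens the coupling of the two sides beyond the distance $1/\tau$.

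Let $E$ be the vector with all components $1$. Set $\check L=\lambda^{-1}L\lambda^{-1}$ and $\check b=\lambda^{-1}b=\ri gQ^{-1}E$. Then
\begin{equation}
Q\check L-\check LQ=\ri g(EE^*-1).
\label{comm}
\end{equation}
The quantities we wish to estimate are
\begin{equation}
Y^\tau_\eta=\log\big(1+\|(\check L-\ri\eta)^{-1}\check b\|^2\big)\quad(\eta\ge0),\qquad Y^\tau=Y^\tau_0 .
\label{Y}
\end{equation}

\head{Lemma 2} \emph{We have $\im\big(Q(L+\ri K)\big)\ge g\lambda^2/2$. If $L$ is invertible, then}
\begin{equation}
Y^\tau=2\log|\det(L+\ri K)|-2\log|\det L| .
\label{quot}
\end{equation}

\head{Proof} Since $L+\ri K=\lambda(\check L+\ri gQ^{-1})\lambda$, we may work with $\check L$. By (\ref{comm}), $\im(Q\check L+\ri g)=\frac g2(EE^*+1)$, which gives the first claim.

Let $u=\check L^{-1}\check b$. As $Q\check L+\ri g=\check LQ+\ri gEE^*$, the rank one determinant formula gives
\[
\det(\check L+\ri gQ^{-1})=(1-u^*E)\det\check L .
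\]
Evaluating (\ref{comm}) on $u$ and using $Q\check b=\ri gE$, we get $u^*E+E^*u=|u^*E|^2-\|u\|^2$. Therefore $|1-u^*E|^2=1+\|u\|^2$. \qed

\noindent\textbf{Remark.} The quotient in (\ref{quot}) is a value of Wilson's wave function \cite{Wil}. The first claim is a Lyapunov inequality of the type considered in \cite{OS}.

\medskip
We record two stability properties. If $d$ is the distance from $0$ to the spectrum of $\check L$, then $0\le Y^\tau-Y^\tau_\eta\le\log(1+\eta^2/d^2)$. Theorem A1 gives $\bP(d\le t)\le Ct\sum_k\lambda_k^2$, whence
\begin{equation}
\|Y^\tau-Y^\tau_\eta\|_2\le C\log\big(2+\eta\min(N,1/\tau)\big).
\label{reg}
\end{equation}
This remains true if a fixed real sequence is added to $v$. Also, for $\eta>0$ the resolvent identity gives
\begin{equation}
|Y^\tau_\eta(v+\xi)-Y^\tau_\eta(v)|\le2\log(1+t)\qquad\text{if } |\xi_k|\le t\eta\lambda_k^2\text{ for all }k .
\label{shift}
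\end{equation}

\subsection{The damped Lax matrices}

Put $c=\exp\sqrt{\log N}$. For $c^3\le R\le N/c^3$ we introduce the damping $\phi_k=c/(|k|+R)$, together with
\[
M_0=L+\ri\phi,\qquad M_1=L+\ri K+\ri\sigma\phi,\qquad
Z^\tau_R=\log|\det M_1|-\log|\det M_0| .
\]
The damping in $M_1$ changes sign at the origin. Nevertheless, by Lemma 2 both matrices
\begin{equation}
A_0=M_0,\qquad A_1=\sigma|Q|^{1/2}M_1|Q|^{-1/2}
\label{A}
\end{equation}
satisfy $\im A\ge\phi\ge1/N$.

Let $G$ denote either $M_0^{-1}$ or $M_1^{-1}$. Up to sign, $G_{kk}$ and $G_{kl}G_{lk}$ coincide with the same expressions for the corresponding $A^{-1}$. Thus (\ref{ward}), (\ref{one}) and Theorem A2 are available.

Set $\eta_k=c/(|k|+c^3)$. We define $m_k=m(x+\ri\eta_k)$ if $G=M_1^{-1}$ and $k<0$, and $m_k=\overline{m(x+\ri\eta_k)}$ otherwise. These numbers are bounded and do not depend on $R$ or $\tau$.

\head{Lemma 3} \emph{For $1\le j\le n_\pm$ we have}
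\[
\Big\|\sum_{1\le\pm k\le j}(G_{kk}-m_k)\Big\|_2\le Cc^{-1/4}(j+cR)\log^2N .
\]

\head{Proof} We treat $k>0$; the other side differs at most by taking adjoints. Let $J=\max(j,cR)$ and $\ell=\lceil J/\sqrt c\,\rceil$. Divide $\{1,\dots,j\}$ into at most $\sqrt c+1$ intervals $B$, all of length $\ell$ except for a possibly shorter last one. On these intervals $\phi\ge c/2J\ge1/\ell$. By Theorem A2, up to an error $CJc^{-1/2}\log^2N$, the sum of the $G_{kk}$ equals the sum of the independent variables
\[
X_B=\tr(H_B-x+\ri\kappa)^{-1},
\]
where $\kappa=\phi$ or $\kappa=\phi+K$.

By Poisson's formula, $X_B$ is the average over a Cauchy variable $s$ of
\[
\tr\big(H_B+s(\kappa-1/\ell)-x+\ri/\ell\big)^{-1}.
\]
Fix $s$. By Theorem A1, the number of eigenvalues of $H_B+s(\kappa-1/\ell)$ within the distance $2^n/\ell$ of $x$ has $L^2$ norm at most $C2^n$. The eigenvalues at distance more than $1$ contribute at most $\ell$ to the trace. Summing over $2^n\le2\ell$ gives $\|X_B\|_2\le C\ell\log N$. By independence,
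\[
\Big\|\sum_B(X_B-\bE X_B)\Big\|_2\le CJc^{-1/4}\log N .
\]
The intervals that start below $Jc^{-1/4}$ contribute at most the same amount to $\sum_B\bE X_B$ and to $\sum_km_k$.

For any other $B$, let $\eta$ be the value of $\eta_k$ at its left end. On $B$ both $\kappa_k/\eta$ and $\eta_k/\eta$ equal $1+O(c^{-1/4})$. Put $G'=(H_B-x+\ri\eta)^{-1}$. The resolvent identity and $\|G'\|_{\mathrm{HS}}^2=|\im\tr G'|/\eta$ give
\[
|X_B-\tr G'|\le Cc^{-1/4}|\im\tr G'| ,
\]
and by (\ref{one}) the right side has mean at most $Cc^{-1/4}\ell$. Theorem A2, now applied to $H$, gives
\[
\bE\tr G'=|B|\,\overline{m(x+\ri\eta)}+O(\eta^{-1}\log^2N),\qquad \eta^{-1}\le CJ/c .
\]
Finally $|m'(\zeta)|\le\pi\|h\|_\infty/\im\zeta$, so that $m_k=\overline{m(x+\ri\eta)}+O(c^{-1/4})$ on $B$. Summation over $B$ completes the proof. \qed

\subsection{The quotient of the determinants}

We now differentiate $Z_R^\tau$ with respect to $\tau$. Let $M$ be $M_0$ or $M_1$, and put $\hat M_{kl}=kl\,M_{kl}$ and $\hat G=\hat M^{-1}$. In terms of $p_k=1/q_k=1/k+\tau\sigma_k$, the off-diagonal entries of $\hat M$ are $-\ri g/(p_k-p_l)$. Their $\tau$-derivatives are $\ri g(\sigma_k-\sigma_l)/(p_k-p_l)^2$.

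For real $y$ let $X_k=(p_k-\ri y)^{-1}$ and $a=XE$. Residue calculus gives
\[
\frac{\sigma_k-\sigma_l}{(p_k-p_l)^2}=\frac1{2\pi}\int(X_kX_l^2-X_k^2X_l)\,\rd y .
\]
So the contribution of the off-diagonal entries to $\partial_\tau\log\det M$ is
\[
\frac{\ri g}{2\pi}\int a^T[X,\hat G]a\,\rd y .
\]
The commutation relation now reads $[X,\hat M]=\ri g(aa^T-X^2)$. It implies
\[
a^T[X,\hat G]a=-\ri g\big((a^T\hat Ga)^2-a^T\hat GX^2\hat Ga\big).
\]
It also gives $a^TWa=\tr(WX^2)$ whenever $\tr(W[X,\hat M])=0$, and this condition holds for $W=\hat G$ and for $W=\hat GX^2\hat G$. Put
\[
F_k=X_k^2/k^2=(1+\tau|k|-\ri yk)^{-2}.
\]
We arrive at the exact formula
\begin{equation}
\partial_\tau\log\det M=\frac{g^2}{2\pi}\int\big((\tr FG)^2-\tr(FGFG)\big)\,\rd y-\ri g\sum_k\sigma_k\lambda_k^2G_{kk}.
\label{loop}
\end{equation}
The last sum comes from $K$ and is present only for $M_1$.

To find the leading part, we drop $\tr(FGFG)$ and replace $G_{kk}$ by $m_k$. The integral $\int F_kF_l\,\rd y$ vanishes when $k$ and $l$ have the same sign. For $k>0>l$ it equals $4\pi|kl|(k-l+2\tau|kl|)^{-3}$. With $f_k=2g\im m(x+\ri\eta_k)$, the leading part of $\partial_\tau Z^\tau_R$ is therefore
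\[
-\frac12\sum_kf_k\lambda_k^2+2\sum_{k>0>l}\frac{f_kf_l\,|kl|}{(k-l+2\tau|kl|)^3}.
\]
Its integral from $0$ to $\tau$ is $-\gamma(\tau)/2$, where
\begin{equation}
\gamma(\tau)=\sum_k\frac{f_k\,\tau}{1+\tau|k|}
-\sum_{k>0>l}f_kf_l\Big(\frac1{(k-l)^2}-\frac1{(k-l+2\tau|kl|)^2}\Big).
\label{gamma}
\end{equation}
Note that $\gamma$ is not random and does not depend on $R$.

\head{Lemma 4} \emph{If $0\le\tau\le1/(c^3R)$, then $\bE\,|2Z_R^0-2Z_R^\tau-\gamma(\tau)|\le c^{-1/5}$.}

\head{Proof} We integrate the errors made in (\ref{loop}) at the parameters $\tau'\in[0,\tau]$. Put $\varrho=\tau'+|y|$ and $\ell=\min(N,1/\varrho)$. Then
\[
|F_k|\le2(1+\varrho|k|)^{-2},\qquad \sum_k|F_k|\le C\ell .
\]

Suppose first that $|y|>1/(c^2R)$. The integrand in (\ref{loop}) equals
\[
\sum_{k\ne l}F_kF_l\,(G_{kk}G_{ll}-G_{kl}G_{lk}).
\]
By Jacobi's theorem on complementary minors, the bracket is, up to sign, $(A^{-1})_{ll}$ times the $kk$ entry of the inverse of $A$ with the site $l$ deleted. The second factor does not involve $v_l$. Two applications of (\ref{one}) bound the mean modulus of the bracket by $C\log^2N$. Hence this region contributes at most $C\tau c^2R\log^2N\le Cc^{-1}\log^2N$, and the same bound holds for the leading part.

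Now let $|y|\le1/(c^2R)$, so that $\varrho\le1$ and $\ell\ge c^2R/2$. On either side of the origin we have $|F_k-F_{k+1}|\le C\varrho(1+\varrho|k|)^{-3}$. Summation by parts and Lemma 3 give
\begin{equation}
\Big\|\sum_{\pm k>0}F_k(G_{kk}-m_k)\Big\|_2\le Cc^{-1/4}\ell\log^2N .
\label{parts}
\end{equation}
By the Cauchy--Schwarz inequality, (\ref{ward}) and (\ref{one}),
\[
\bE\,|\tr(FGFG)|\le C\max_l\frac{|F_l|}{\phi_l}\sum_k|F_k|\le C\ell^2/c .
\]
So the mean error in the integrand is at most $Cc^{-1/4}\ell^2\log^4N$. The integral of $\ell^2$ over this region of $(\tau',y)$ is at most $C\log N$.

The last sum in (\ref{loop}) is covered by (\ref{parts}) with $y=0$. Altogether the error is at most $Cc^{-1/4}\log^5N$, which is below $c^{-1/5}$ for large $N$. \qed

\subsection{Removing the damping}

The damping can be produced by averaging over random real shifts of the potential, and these shifts are too small to alter its law appreciably. Revealing them one scale at a time gives concentration.

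\head{Lemma 5} \emph{For every $\eps>0$ we have, uniformly in $n_\pm$,}
\[
\bP\big(|Y^0-D(x)\log N|>\eps\log N\big)\le C_\eps(\log N)^{-1/2}.
\]

\head{Proof} Let $R_n=c^{3(n+1)}$, and let $n_*$ be the largest integer with $R_{n_*+1}\le N$. Then $n_*\le\sqrt{\log N}$. For $0\le n\le n_*$, let $\phi^n$ be the damping with $R=R_n$ and put $\tau_n=1/R_{n+1}$. Set $\phi^{n_*+1}=0$ and $\tau_{n_*+1}=0$.

Take standard Cauchy variables $s_n^\pm$, $1\le n\le n_*+1$, independent of each other and of $v$, and define
\[
v^n_k=v_k+\sum_{j=1}^ns_j^{\sigma_k}(\phi_k^{j-1}-\phi_k^j),\qquad v^*=v^{n_*+1}.
\]
Outside an event of probability $Cn_*c^{-1/4}$, all $|s_j^\pm|$ are at most $c^{1/4}$. Since $\|\phi^0\|_{\ell^2}^2\le2/c$, it follows from (\ref{TV}) that
\begin{equation}
\mathrm{dist}_{\mathrm{TV}}(v^n,v)\le c^{-1/5}\qquad(0\le n\le n_*+1).
\label{close}
\end{equation}
It therefore suffices to prove the assertion for $Y^0(v^*)$.

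Let $\cY_n^\tau$ be the conditional expectation of $Y^\tau(v^*)$ given $v$ and $s_1^\pm,\dots,s_n^\pm$. We compute it from (\ref{quot}) by Poisson's formula, one variable at a time. By Lemma 2, the determinant of $L+\ri K$ has no zeros when $\im s_j^+\ge0$ and $\im s_j^-\le0$ for all $j$. So in this determinant the unrevealed $s_j^\pm$ are replaced by $\pm\ri$. For $\eta>0$, the determinant of $L+\ri\eta$ has no zeros when all $\im s_j^\pm\ge0$. Here every unrevealed variable is replaced by $\ri$, and we let $\eta\downarrow0$ by monotone convergence. The result is
\[
\cY_n^\tau=2Z^\tau_{R_n}(v^n)\qquad(0\le n\le n_*).
\]

By Lemma 4, Markov's inequality and (\ref{close}), outside an event of probability $Cn_*c^{-1/5}$ we have
\[
|\cY_n^0-\cY_n^{\tau_j}-\gamma(\tau_j)|\le1\qquad\text{whenever } j\in\{n,n+1\},\ 0\le n\le j\le n_* .
\]
We insert this into the telescoping sum of the $\cY_n^0-\cY_{n-1}^0$. In each difference the terms $\gamma(\tau_n)$ cancel, and we obtain
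\begin{equation}
Y^0(v^*)=\gamma(\tau_0)+\cY_0^{\tau_0}+\sum_{n=1}^{n_*+1}\Delta_n+O(n_*),\qquad
\Delta_n=\cY_n^{\tau_n}-\cY_{n-1}^{\tau_n}.
\label{tele}
\end{equation}
It remains to examine the first three terms.

In (\ref{gamma}) with $\tau=\tau_0=c^{-6}$, the coefficients of $f_k$ and of $f_kf_l$ are positive. Their sums are $2\log N+O(\log c)$ and $\log N+O(\log c)$, respectively. Since $\eta_k\le c^{-2}$, we have $f_k\to f(x)$ uniformly in $k$. Hence
\[
\gamma(\tau_0)=(D(x)+o(1))\log N .
\]

Next, $\cY_0^{\tau_0}\ge0$, and $Y_1^\tau=\log(1+\im b^*(L-\ri\lambda^2)^{-1}b)$. Poisson's formula in the lower half-planes and Jensen's inequality give
\[
\bE\,Y_1^{\tau_0}(v^*)\le\log\Big(1+\sum_k|b_k|^2/\phi^0_k\Big)\le C\log c .
\]
Together with (\ref{reg}), this shows that $\bE\,\cY_0^{\tau_0}\le C\sqrt{\log N}$.

Finally, the $\Delta_n$ are martingale differences, hence orthogonal. Let $v'$ be obtained from $v^*$ by setting $s_n^\pm=0$. As $v'$ does not involve $s_n^\pm$, we have
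\[
\|\Delta_n\|_2\le\|Y^{\tau_n}(v^*)-Y^{\tau_n}(v')\|_2 .
\]
For $\tau=\tau_n$ and $\eta=c^4/R_{n-1}$ one has $0\le\phi^{n-1}-\phi^n\le\eta\lambda^2$ and $\eta\min(N,1/\tau_n)\le c^{10}$. We apply (\ref{reg}) to $v^*$ and to $v'$, conditionally on the Cauchy variables, and we apply (\ref{shift}) with $t=|s_n^+|+|s_n^-|$. This gives $\|\Delta_n\|_2\le C\log c$, so that
\[
\Big\|\sum_n\Delta_n\Big\|_2^2\le C(\log N)^{3/2}.
\]
The lemma follows from (\ref{tele}) by the inequalities of Markov and Chebyshev. \qed

\subsection{The spectral measure on the line}

Let $\eta>0$ be small, $\zeta=x+\ri\eta$ and $N=\lfloor\eta^{-1}\log^3(1/\eta)\rfloor$. Apply Theorem A2 to an interval of $N$ sites. At some site in the middle half of the interval, the diagonal resolvent entries of $H$ and of its restriction differ in mean by at most $C\log^2N/(N\eta)$. After a translation we obtain a non-random $\Lambda$, with $N/5\le n_\pm\le N$, such that
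\[
\bE\Big|\frac1{v_0-w(\zeta)}-\frac1{v_0-w_\Lambda(\zeta)}\Big|\le\frac C{\log N}.
\]
Here $w_\Lambda$ is the analogue of (\ref{w}) for $H_\Lambda$, so that $\im w_\Lambda(\zeta)=\eta\exp Y^0_\eta$.

Put $d=|w-w_\Lambda|/\im w$. Since $|v_0-w_\Lambda|\le(1+d)|v_0-w|$, the modulus above is at least $\frac d{1+d}\im(v_0-w)^{-1}$. Integration over $v_0$ yields
\begin{equation}
\bE\Big(\tilde h(w(\zeta))\,\frac d{1+d}\Big)\le\frac C{\log N}.
\label{hyp}
\end{equation}

Now let $\eta$ run through the sequence $\exp(-n^3)$. The bounds (\ref{hyp}) and Lemma 5 are then summable in $n$. By (\ref{reg}), so is $\bP(Y^0-Y^0_\eta>\eps\log N)$. Hence, almost surely, $Y_\eta^0/\log(1/\eta)\to D(x)$, and $d\to0$ on the event that $w(x+\ri0)$ exists and $\tilde h(w(x+\ri0))>0$.

The function $\im w(x+\ri\eta)/\eta$ is monotone in $\eta$, and $(n+1)^3/n^3\to1$. So for almost every $x$, almost surely on that event,
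\begin{equation}
\im w(x+\ri\eta)=\eta^{1-D(x)+o(1)}\qquad(\eta\downarrow0).
\label{power}
\end{equation}
Neither side involves $v_0$. By (\ref{aver}) and Fubini's theorem, (\ref{power}) holds almost surely for $\mu$-almost every $x$. For these $x$ we may also assume that $w(x+\ri0)$ is finite and that $\rho(x)>0$. By Lemma 1, we may then assume that $0<D\le1$, where $D=D(x)$.

The passage from (\ref{power}) to $\mu$ follows a standard pattern (compare \cite{dRJLS}). Consider
\[
P_\eta=\int\frac{\eta^2\,\mu(\rd y)}{(y-x)^2+\eta^2}=\frac{\eta\,\im w(x+\ri\eta)}{|v_0-w(x+\ri\eta)|^2}.
\]
For $\mu$-almost every $x$, the quotient $P_\eta/\eta$ has a limit in $(0,\infty]$. Moreover $P_\eta\le\eta/\im w=\eta^{D+o(1)}$. If $D=1$, these two facts give $P_\eta=\eta^{D+o(1)}$. If $D<1$, then $w(x+\ri0)$ is real, so the positivity of the limit forces $w(x+\ri0)=v_0$. Therefore
\[
|v_0-w(x+\ri\eta)|\le\int_0^\eta\im w(x+\ri t)\,\frac{\rd t}t=\eta^{1-D+o(1)},
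\]
and again $P_\eta=\eta^{D+o(1)}$.

Write $I_r=[x-r,x+r]$. Then $\mu(I_r)\le2P_r=r^{D+o(1)}$. For the reverse bound, take $r=\eta^{1-\eps}$ and sum the upper bound over dyadic shells outside $I_r$. This gives
\[
P_\eta\le\mu(I_r)+\eta^2r^{D-2+o(1)}=\mu(I_r)+\eta^{D+\eps(2-D)+o(1)}.
\]
Hence $\mu(I_r)\ge r^{D/(1-\eps)+o(1)}$ for every $\eps\in(0,1)$.

An atom has local dimension $0$, and an absolutely continuous component has local dimension $1$ almost everywhere. By translation invariance, the same conclusions hold for the spectral measure at every site. We have thus proved our main result.

\head{Theorem 6} \emph{Let $g>0$ and $\sqrt h\in H^1(\mathbb R)$, and let $\rho$ be the density of states of the operator (\ref{H}). Almost surely, for $\mu$-almost every $x$,}
\[
\lim_{r\downarrow0}\frac{\log\mu([x-r,x+r])}{\log r}=1-\big(1-2\pi g\rho(x)\big)^2>0 .
\]
\emph{Almost surely $H$ has no eigenvalues, and its spectral measures are purely singular continuous on the set where $2\pi g\rho<1$. In particular, if $2\pi g\|h\|_\infty<1$, then the whole spectrum is purely singular continuous.}

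\head{Remark} For Cauchy disorder of width $\Gamma$, Lloyd's formula \cite{Llo} gives $m(\zeta)=((T-\zeta-\ri\Gamma)^{-1})_{00}$, that is,
\[
f(x)=\frac1\pi\Big(\arctan\frac{x+\pi g}\Gamma-\arctan\frac{x-\pi g}\Gamma\Big)\in(0,1).
\]
In this case the spectrum is purely singular continuous for all $g$ and $\Gamma$, and its local dimension $2f-f^2$ is an elementary function.

\section{Discussion}

Theorem 6 shows that the condition $r>d$ in the localization theorem of \cite{AM} is sharp for $d=1$, however strong the disorder. By the standard relation between local and global dimensions \cite{Fal}, the restriction of $\mu$ to a Borel set $J$ is carried by a set of Hausdorff dimension at most $\sup_JD$. It also vanishes on every set of dimension less than $\inf_JD$.

The finite matrices of \cite{BGS} behave in the same way. If $v_0$ is chosen so that $x$ is an eigenvalue of $H_\Lambda$, then the normalized eigenvector satisfies $|\psi(0)|^2=\exp(-Y^0)$. By spectral averaging, Lemma 5 therefore says that the eigenvectors near the energy $x$ place, on average, almost all their weight on components with $|\psi(k)|^2=N^{-D(x)+o(1)}$. The expression $1-(1-f)^2$ has the same form as the value $1-(1-a)^2$ that Bogomolny and Giraud \cite{BG2} conjectured for the unitary Ruijsenaars--Schneider ensemble with parameter $0<a<1$. In our model the role of $a$ is played by $f(x)$, and the disorder enters only through this number.

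Some questions remain open. For a general density $h$ and weak disorder, we have not excluded that $f=1$ on a set of positive measure. On such a set the dimension formula holds with $D=1$, but it does not decide between absolutely and singular continuous spectrum. Densities with jumps, such as the uniform one, are not covered, because (\ref{TV}) fails for them. Finally, we have computed the dimension seen from a typical point of the spectral measure, and not the full multifractal spectrum.

\appendix
\section{Appendix}

The first estimate below is due to Wegner \cite{Weg} and Minami \cite{Min}. For a general Hermitian background see \cite{CGK}.

\head{Theorem A1} \emph{Add to a fixed Hermitian $n\times n$ matrix a diagonal matrix whose entries are independent, with densities bounded by $h_1,\dots,h_n$. The number $\nu$ of eigenvalues of the sum in an interval $I$ satisfies}
\[
\bE\,\nu\le|I|\sum_kh_k,\qquad \bE\,\nu(\nu-1)\le C\big(n|I|\max_kh_k\big)^2 .
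\]

The second estimate is deterministic. It rests on the familiar fact that a Cauchy matrix with separated nodes is close to a matrix of small rank.

\head{Theorem A2} \emph{Let $A$ be one of the matrices (\ref{A}), or the operator $H-x+\ri\phi$ with a constant $\phi\ge1/N$. Let $I$ be a set of at most $N$ consecutive integers indexing $A$, divided into $n$ intervals $B$, and let $A_B$ be the corresponding principal submatrices. Then}
\[
\sum_B\sum_{k\in B}\big|(A^{-1})_{kk}-(A_B^{-1})_{kk}\big|\le\frac{Cn\log^2N}{\min_I\phi}.
\]

\head{Proof} For $0\le s\le N$ and $d\ge1$, the function $1/(s+d)$ can be approximated within $N^{-6}d^{-2}$ by a sum of $C\log^2N$ products $\alpha(s)\beta(d)$. Indeed, for $d\ge N^2$ we take eight terms of the geometric series in $s/d$. For $d<N^2$ with $2^j\le d<2^{j+1}$, we take $C\log N$ terms of the expansion about $d=3\cdot2^{j-1}$, whose ratio is at most $1/3$.

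Let $A^\flat$ arise from $A$ by deleting all entries that link some $B$ to its complement. Then $\im A^\flat\ge\phi$. Put $\tilde A=\phi^{-1/2}A\phi^{-1/2}$, and define $\tilde A^\flat$ in the same way. Both have inverses of norm at most $1$.

The deleted entries of $\tilde A$ form at most $6n$ rectangular blocks. Up to transposition, each has the form $u_ku'_l/(s_k+d_l)$ with $k\in B$, $0\le s_k\le N$, $d_l\ge1$ and $|u_ku_l'|\le CN^{3/2}$. For the coupling across the origin this follows from
\[
|k|+|l|+2\tau|kl|=(1+2\tau|l|)\Big(|k|+\frac{|l|}{1+2\tau|l|}\Big).
\]
In the infinite case the $d_l$ within a block are distinct integers, and in the finite case there are at most $CN^2$ entries. So $\tilde A-\tilde A^\flat$ is the sum of a matrix of rank at most $Cn\log^2N$ and a matrix of trace norm at most $C$.

By the resolvent identity, the same is true of $\tilde A^{-1}-(\tilde A^\flat)^{-1}$. This difference also has operator norm at most $2$, so its trace norm is at most $Cn\log^2N$. The trace norm dominates the sum of the moduli of the diagonal entries, and the claim follows. \qed

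\end{document}
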